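\documentclass[a4paper,10pt]{amsart}

\usepackage{amssymb,amsthm,amsmath,mathrsfs}

\theoremstyle{plain}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Thm}[Lemma]{Theorem}
\newtheorem{Prop}[Lemma]{Proposition}
\newtheorem{Cor}[Lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\CCC}{\mathcal{C}}
\newcommand{\DDD}{\mathcal{D}}
\newcommand{\FFF}{\mathcal{F}}
\newcommand{\GGG}{\mathcal{G}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\PPP}{\mathscr{P}}
\newcommand{\Fl}{\mathfrak{l}}
\newcommand{\Fm}{\mathfrak{m}}
\newcommand{\Fp}{\mathfrak{p}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\perf}{\mathrm{perf}}
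\DeclareMathOperator{\BT}{BT}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tot}{Tot}

\begin{document}

\title[Dieudonn\'e theory for flat commutative groups]
{Dieudonn\'e theory over the Zink ring for flat commutative group schemes and group stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the classification of $p$-divisible groups by Dieudonn\'e displays to all flat commutative group schemes of finite presentation which are killed by a power of $p$, in any dimension, and further to smooth commutative group stacks. The linear objects are perfect complexes over the Zink ring with $F$ and $V$ adjoined. The prime $2$ is included.
\end{abstract}

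\maketitle

\section*{Introduction}

Let $R$ be a ring in which a prime $p$ is nilpotent and for which $R_{\red}$ is perfect. Following \cite{BMV} we call such rings \emph{nilperfect}. When the nilradical of $R$ is bounded nilpotent, Lau \cite[Theorem A]{Lau}, extending work of Zink \cite{Zink} and of Gabber, proved that $p$-divisible groups over $R$ are equivalent to Dieudonn\'e displays over the Zink ring $\WW(R)$. This ring has since been defined for all nilperfect rings, under the name of sheared Witt vectors \cite{Drinfeld,Lau-Gerbe,BMV}. Hoff and Lau \cite{HL} have extended the equivalence to these rings, and by descent to all rings in which $p$ is nilpotent.

What remains is the restriction on the groups. Over a perfect field, Dieudonn\'e theory describes all commutative algebraic groups killed by a power of $p$ \cite[Ch.~V]{DG}. Over a general base, finite locally free group schemes are classified by prismatic $F$-gauges, by Madapusi and Mondal \cite{MM} building on \cite{GM}, and the connected ones by complexes of Cartier modules, by Kothari and Mundinger \cite{KM}. In positive dimension, Romagny and Tossici \cite{RT} treat smooth unipotent groups over the dual numbers of a perfect field. We show that the Zink ring gives a classification in the full generality of the classical theory. The groups need not be finite, smooth, connected, unipotent, affine, or separated.

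Let $D_R=\WW(R)[F,V]$ be the Dieudonn\'e ring formed with the Zink ring; see \ref{Subse-D}. It acts on the sheaf $\WW$ on the category of $R$-algebras. For a complex $M$ of left $D_R$-modules we put
\[
Z(M)=\RHom_{D_R}(M,\WW)[1],\qquad
\Lie(M)=\RHom_{D_R}(M,D_R/D_RF)[1].
\]
The first is a complex of abelian sheaves and the second is a complex of $R$-modules. Let $\CCC_R$ be the category of perfect complexes $M$ over $D_R$ which are killed by a power of $p$ and for which $\Lie(M)$ is perfect over $R$. We write $M_k=D_k\otimes^L_{D_R}M$ for the fibre at a residue field $k$ of $R$.

\begin{MainThm}
\label{Th-A}
Let $R$ be nilperfect. The functor $Z$ is an anti-equivalence of exact categories from the objects of $\CCC_R$ whose fibres lie in degree zero to the category $\GGG_R$ of commutative group algebraic spaces over $R$ which are flat, of finite presentation, and killed by a power of $p$. For $G=Z(M)$ and every nilperfect $R$-algebra $A$ we have
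\[
R\Gamma_{\mathrm{fppf}}(A,G)\cong\RHom_{D_R}(M,\WW(A))[1].
\]
The group $G$ is smooth if and only if $\Lie(M)$ is a projective module in degree zero, and $G$ is finite if and only if the cone $M/V$ is perfect over $R$.
\end{MainThm}

Besides finite locally free group schemes and flat unipotent groups, $\GGG_R$ contains the quasi-finite $p^n$-torsion of semi-abelian schemes, all constructible \'etale sheaves of $p$-groups, and all extensions of these. For \'etale sheaves the theorem is a Riemann--Hilbert correspondence of the type of \cite{EK,BL}.

Theorem \ref{Th-A} does not yet reach an arbitrary smooth commutative group $G$, because $G[p^n]$ need not be flat. This happens for N\'eron models with additive reduction. However, the quotient stack of $p^n:G\to G$ is always smooth. Let $\SSS_R$ be the $2$-category of strictly commutative group stacks over $R$ which are algebraic, smooth, of finite presentation, and killed by a power of $p$. It contains $\GGG_R$ by $G\mapsto BG=G[1]$. We call $M\in\CCC_R$ a \emph{Dieudonn\'e complex} if $\Lie(M)$ has Tor-amplitude in $[0,1]$ and all fibres $M_k$ lie in degrees $-1$ and $0$.

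\begin{MainThm}
\label{Th-B}
For every nilperfect ring $R$ the functor $M\mapsto Z(M)[1]$ is an anti-equivalence
\[
(\text{Dieudonn\'e complexes over }R)\to\SSS_R .
\]
It is compatible with base change, and it preserves and detects exact triangles.
\end{MainThm}

Both theorems extend by descent to all rings in which $p$ is nilpotent (Corollary \ref{Co-general}). For $p=2$, smoothness of the stacks cannot be weakened to flatness (Remark \ref{Re-sharp}). Passing to the limit we can drop the torsion hypothesis.

\begin{MainThm}
\label{Th-C}
Let $R$ be nilperfect. The functor $Z$ is an anti-equivalence from derived $p$-complete complexes $M$ over $D_R$ such that $M/p$ is a Dieudonn\'e complex to derived $p$-complete complexes of sheaves $\FFF$ with $\FFF/p\in\SSS_R$. The latter category contains the derived $p$-completion $G^\wedge$ of every $p$-divisible group $G$ and of every smooth commutative group algebraic space $G$ of finite presentation. If $G$ is the $p$-divisible group of a Dieudonn\'e display $\PPP$, then $G^\wedge$ corresponds to the $p$-completion of the two-term complex $M(\PPP)$ of \ref{Subse-displays}.
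\end{MainThm}

So Dieudonn\'e displays form a full subcategory, on which $Z$ is the equivalence of \cite{Lau,HL}. As an application we get a Serre--Tate theorem for all smooth commutative groups (Corollary \ref{Co-ST}).

\subsubsection*{The proof}

In characteristic $p$ the relation $p=VF$ shows that $Z(M)$ is built from $\GG_a$ and finite group schemes, which gives representability. Similar d\'evissages appear in \cite{BO,GM,HL}. Over a perfect ring, a theorem of Breen implies that $Z$ is fully faithful after inverting Frobenius. This reduces full faithfulness to Frobenius kernels, where it follows from the classification of $p$-divisible groups. Thus the known case of $p$-divisible groups over perfect local rings is an input. As in \cite{Lau,GM,HL} we pass from $R_{\red}$ to $R$ by deformation theory. Essential surjectivity is reduced by descent to valuation rings, as in Gabber's treatment of $p$-divisible groups over perfect rings. There we decompose flat groups into finite, \'etale and additive pieces, and group stacks into pieces covered by Witt groups.

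\medskip

Base rings are commutative, and $p$ is nilpotent in them. Derived categories $\DDD(\ldots)$ are stable $\infty$-categories with cohomological indexing. Tensor products of complexes are derived, and $M/a$ denotes the cone of $a$. Finite presentation includes quasi-compact and quasi-separated.

\setcounter{tocdepth}{1}
\tableofcontents

%---------------------------------------------------------------

\section{The Dieudonn\'e ring}

\subsection{Preliminaries}

We use the topology generated by Zariski coverings and by filtered colimits of faithfully flat algebras of finite presentation, on rings of cardinality below a large strong limit cardinal. A complex of sheaves $\FFF$ is called \emph{finitary} if $R\Gamma(-,\FFF)$ commutes with filtered colimits of rings. A finitary complex of fppf sheaves which is bounded below satisfies descent for our coverings. So for groups of finite presentation our cohomology is fppf cohomology.

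Every ring $B$ has the covering $\tilde B=B[x_b^{1/p^\infty}]/(x_b-b)_{b\in B}$, which is functorial and commutes with filtered colimits. The terms of its \v Cech nerve are semiperfect modulo $p$, hence nilperfect. Thus a sheaf is determined by its values on nilperfect rings.

We identify strictly commutative group stacks with complexes of sheaves in degrees $-1,0$ \cite[XVIII, 1.4]{SGA4}.

\begin{Lemma}
\label{Le-BD}
Let $X$ be a flat algebraic group stack of finite presentation over $R$. On complexes $\FFF$ with a fixed lower bound, $\RHom(X,\FFF)$ commutes with filtered colimits. If $\FFF$ is finitary, it also commutes with filtered colimits of base rings. If $X$ is smooth and $R\Gamma(A,\FFF)=0$ for all $A$ which are \'etale over a polynomial algebra $R[x_1,\ldots,x_d]$, then $\RHom(X,\FFF)=0$.
\end{Lemma}

\begin{proof}
There is a functorial resolution of $X$ whose terms are finite sums of objects $\ZZ[X^r]$; apply the Breen--Deligne resolution \cite[Lecture IV]{Scholze} to a simplicial abelian sheaf representing $X$. Each $X^r$ has a hypercovering by affine schemes which are smooth over $X^r$. The assertions follow from the resulting first quadrant spectral sequences.
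\end{proof}

Call a bounded below complex of sheaves $\FFF$ \emph{algebraic} if for every $n$ the higher stack $\tau^{\le0}(\FFF[n])$ is an Artin stack of finite presentation. By \cite{Toen}, higher Artin stacks can be defined equally with smooth or with fppf atlases.

\begin{Lemma}
\label{Le-alg}
The algebraic complexes form a thick subcategory which contains the flat algebraic group stacks of finite presentation. If $\FFF$ is algebraic and $\tau^{\le0}\FFF$ has trivial fibres, then $\tau^{\le0}\FFF=0$.
\end{Lemma}

\begin{proof}
For a flat group stack, the unit section of each delooping is an fppf atlas. Stability under shifts is clear, and fibres of maps give fibre products of stacks. If $\FFF\oplus\FFF'$ is algebraic, so is the fibre $\FFF\oplus\FFF[-1]$ of the idempotent with image $\FFF'$. Inductively $\FFF\oplus\FFF[-2m-1]$ is algebraic for all $m$, so $\FFF$ is algebraic.

For the last assertion we may assume by induction that $\tau^{\le-1}\FFF=0$. Then $\tau^{\le0}\FFF$ is a group algebraic space of finite presentation with trivial fibres. It is unramified, so its unit section is a surjective open immersion.
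\end{proof}

In particular, a homomorphism in $\SSS_R$ which is an isomorphism on all geometric fibres is an isomorphism. Indeed, it is faithfully flat by the fibrewise criterion, and its kernel is trivial.

\subsection{The Zink ring}

Let $A$ be nilperfect, and let $\hat W(A)\subseteq W(A)$ be the ideal of Witt vectors with finitely many non-zero components, all nilpotent. Let $Q(A)=W(A)/\hat W(A)$, let $Q^{\perf}(A)$ be its inverse limit along the Frobenius $f$, and put
\[
\WW(A)=W(A)\times_{Q(A)}Q^{\perf}(A).
\]
This is the Zink ring of \cite{Lau} if the nilradical is bounded nilpotent, and it is $W(A)$ if $A$ is perfect. It carries $f$ and the modified Verschiebung $\vv$. We recall the following from \cite[\S2]{HL} and \cite{BMV}.

\begin{enumerate}
\item[(W1)] We have $\vv(f(a)b)=a\vv(b)$ and $f\vv=\theta$, where $\theta=p$ for odd $p$ and $\theta=2-[4]$ for $p=2$. The map $\vv^m$ is injective with cokernel $W_m(A)$. If $pA=0$, then $f\vv=\vv f=p$, and $f$ is induced by the Frobenius of $A$.
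\item[(W2)] For a nilpotent ideal $J$, the map $\WW(A)\to\WW(A/J)$ is surjective with kernel $\hat W(J)$.
\item[(W3)] The ring $\WW(A)$ is derived $p$-complete. We have $\WW(A)/\hat W(A)=Q^{\perf}(A)$, and on this ring $p$ is injective with cokernel $A_{\red}$.
\item[(W4)] The map of sheaves $f:\WW\to\WW$ is surjective with kernel $\hat W[f]$.
\end{enumerate}

By (W3) there is an exact triangle
\begin{equation}
\label{Eq-Wp}
\hat W(A)/p\to\WW(A)/p\to A_{\red}.
\end{equation}
We have $R\Gamma(A,\WW)=\WW(A)$ by Proposition \ref{Pr-acyclic}. So for every ring $B$ the \v Cech complex of $\tilde B$ computes $R\Gamma(B,\WW)$. It follows from \eqref{Eq-Wp} that $\WW/p$ is finitary. If $J\subseteq B$ is an ideal of square zero, then $\hat W(J)=\bigoplus_{i\ge0}\vv^i[J]$, and (W2) together with flat descent for $J$ gives an exact triangle
\begin{equation}
\label{Eq-WJ}
\hat W(J)\to R\Gamma(B,\WW)\to R\Gamma(B/J,\WW).
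\end{equation}

\subsection{The ring $D_R$}
\label{Subse-D}

From now on $R$ is nilperfect. Let
\[
D_R=\bigoplus_{i>0}V^i\WW(R)\oplus\WW(R)\oplus\bigoplus_{j>0}\WW(R)F^j
\]
with the relations $Fa=f(a)F$, $aV=Vf(a)$, $FV=\theta$ and $VaF=\vv(a)$. This is a graded ring: each summand acts faithfully on $\WW(R)$, with $F=f$ and $V=\vv$, and the product is composition of operators. We write $D$ for $D_R$ when $R$ is understood. Put
\[
R[V]=D/DF=\bigoplus_{i\ge0}V^iR,\qquad R[F]=D/VD=\bigoplus_{j\ge0}RF^j .
\]
The first is a $(D,R)$-bimodule and the second is an $(R,D)$-bimodule. We have $M/V=R[F]\otimes_DM$. If $pR=0$, both are quotient rings of $D$. If $R$ is perfect, then also $M/F=R[V]\otimes_DM$, and $M/p$ is an extension of $M/V$ by a Frobenius twist of $M/F$.

For an ideal $J$ of square zero in an $R$-algebra we have $\hat W(J)=R[V]\otimes_RJ$ as $D$-modules. If $R=R'/J$ with $J^2=0$, then $D_{R'}\to D_R$ is surjective, and its kernel is
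\begin{equation}
\label{Eq-DJ}
D_J=\bigoplus_{i,j\ge0}V^i[J]F^j=R[V]\otimes_RJ\otimes_RR[F].
\end{equation}
It has square zero, since $F[x]=[x]V=0$ for $x\in J$.

%---------------------------------------------------------------

\section{Dieudonn\'e complexes}

The functors $Z$ and $\Lie$ on perfect complexes commute with base change. For $M\in\CCC_R$ the complex $Z(M)$ is finitary. For an ideal $J$ of square zero in an $R$-algebra $B$, the triangle \eqref{Eq-WJ} gives a functorial exact triangle
\begin{equation}
\label{Eq-def}
\Lie(M)\otimes_RJ\to R\Gamma(B,Z(M))\to R\Gamma(B/J,Z(M)).
\end{equation}
We will often use that a complex $M$ killed by $p^r$ is a direct summand of $M/p^r$. In particular, the perfect complexes killed by a power of $p$ form the thick subcategory generated by $D/p$.

\subsection{Characteristic $p$}

Let $pR=0$. For a complex $L$ of right $R[V]$-modules, the action of $V$ gives a map $\lambda:L^{(p)}\to L$ in $\DDD(R)$, and there is the standard triangle
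\begin{equation}
\label{Eq-standard}
L^{(p)}\otimes_RR[V]\xrightarrow{V-\lambda}L\otimes_RR[V]\to L .
\end{equation}
Assume that $L$ is perfect over $R$ with amplitude in $[a,b]$. Then $L$ is perfect over $R[V]$. Representing $\lambda$ by a chain map, we also see that $L$ is isomorphic to a complex in degrees $[a,b]$ of $R[V]$-modules which are finite projective over $R$. The same holds for left $R[F]$-modules, and for left $R[V]$-modules if $R$ is perfect.

If $R$ is perfect, the duality $\RHom_{R[V]}(-,R[V])[1]$ preserves the modules which are finite projective over $R$, again by \eqref{Eq-standard}. For perfect $M$ it exchanges $M/F$ and $\Lie(M)$. Thus $\Lie(M)$ is perfect over $R$ if and only if $M/F$ is. If $M$ is a Dieudonn\'e complex, then
\begin{equation}
\label{Eq-MF}
M/F\cong\cone(N_1\to N_0)
\end{equation}
with $R[V]$-modules $N_i$ which are finite projective over $R$.

\begin{Lemma}
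\label{Le-height-one}
Let $pR=0$. If $\Fl$ is a right $R[V]$-module which is projective of rank $n$ over $R$, then $\Fl\otimes^L_{R[V]}\hat W[f]$ is a finite locally free group scheme of order $p^n$.
\end{Lemma}

\begin{proof}
We may assume that $\Fl$ is free. By \eqref{Eq-standard} the complex is the cone of $V-\lambda$ on $\hat W[f]^n$, where $\lambda$ is a matrix over $R$. Let $J$ be a nilpotent non-unitary $R$-algebra with $x^p=0$ for all $x\in J$. We claim that
\[
J^n\times\hat W(J)^n\to\hat W(J)^n,\qquad(x,y)\mapsto[x]+(V-\lambda)y
\]
is bijective. If $J^2=0$ this is division with remainder in $\bigoplus_i V^i[J]^n$. In general let $J'$ be the last non-zero power of $J$. The map is equivariant for the free translation actions of the corresponding groups for $J'$, so the claim follows by induction. Since $\hat W[f](A)$ is a filtered union of such groups $\hat W(J)$, the map $V-\lambda$ is injective, and its cokernel is represented by the scheme $\alpha_p^n$.
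\end{proof}

\begin{Lemma}
\label{Le-thick}
If $pR=0$ and $M\in\CCC_R$, then $Z(M)$ lies in the thick subcategory generated by $\GG_a$ and the finite locally free group schemes. In particular $Z(M)$ is algebraic.
\end{Lemma}

\begin{proof}
By (W1) and (W4), multiplication by $p$ on $\WW$ has kernel $\hat W[f]$ and cokernel $\GG_a$. So $Z(M)/p$ is an extension of $\RHom_D(M,\GG_a)[1]$ by $\Lie(M)\otimes_{R[V]}\hat W[f][1]$. Now apply Lemma \ref{Le-height-one}.
\end{proof}

\subsection{Perfect fields}

Over a perfect ring $R$ we call the following $D$-modules \emph{elementary}, where $h$ is monic of positive degree:
\[
R[F],\qquad R[F]/R[F]h,\qquad R[V]/R[V]h .
\]
They lie in $\CCC_R$ and are stable under derived base change to perfect rings.

\begin{Lemma}
\label{Le-field}
Let $k$ be a perfect field and $M\in\CCC_k$.
\begin{enumerate}
\item[(i)] Each $H^i(M)$ is a finite successive extension of elementary modules.
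\item[(ii)] The $i$-th cohomology sheaf of $Z(M)$ is $Z(H^{-i}(M))$. It is an algebraic group, which is trivial only if $H^{-i}(M)=0$.
\item[(iii)] If $M$ lies in degree zero, then $\Lie(M)$ lies in degrees $0,1$, and it lies in degree zero if and only if $Z(M)$ is smooth.
\end{enumerate}
\end{Lemma}

\begin{proof}
The module $N=H^i(M)$ is finitely generated since $D_k$ is noetherian, and $N/FN\subseteq H^i(M/F)$ has finite dimension. As $VN/pN$ is a quotient of $N/FN$, the module $N$ is finitely generated over the noetherian ring $W(k)[F]$. So the quotients of the filtration $N\supseteq VN\supseteq pN\supseteq\ldots$ are finitely generated $k[F]$-modules or finite dimensional $k[V]$-modules. This gives (i).

For the three types of elementary modules, $Z$ gives respectively $\GG_a$, the kernel of an isogeny of $\GG_a$ of degree $p^{\deg h}$, and, by Lemma \ref{Le-height-one}, a finite group scheme of order $p^{\deg h}$. This gives (ii). In the first case $\Lie$ is $k$. In the other two cases it lies in degrees $0,1$ and has Euler characteristic zero. Hence in (iii) the Euler characteristic of $\Lie(M)$ is $\dim Z(M)$, while $H^0(\Lie(M))$ is the Lie algebra of $Z(M)$ by \eqref{Eq-def}.
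\end{proof}

\begin{Cor}
\label{Co-field}
Let $R$ be nilperfect and $M\in\CCC_R$. If the fibres of $M$ lie in degree zero, or if $Z(M)[1]\in\SSS_R$, then $M$ is a Dieudonn\'e complex.
\end{Cor}

\begin{proof}
We may assume that $R$ is a field. In the second case $M$ lies in degrees $-1,0$, and $Z(H^{-1}(M))$ is smooth because $Z(M)[1]$ is a gerbe over it. Now use Lemma \ref{Le-field} (iii).
\end{proof}

\subsection{Passing to the limit}

\begin{Lemma}
\label{Le-limit}
The category $\CCC_R$ and the category of Dieudonn\'e complexes commute with filtered colimits of nilperfect $\FF_p$-algebras $R=\varinjlim R_i$.
\end{Lemma}

\begin{proof}
By \eqref{Eq-Wp} the complex $\RHom_D(D/p,D/p)$ commutes with the colimit. Hence so does the thick subcategory generated by $D/p$. Let $M_i$ be an object of it over $R_i$, with base change $M$ to $R$.

Assume that $\Lie(M)$ is perfect over $R$. Represent it by a bounded complex of $R[V]$-modules which are finite projective over $R$. This complex descends to some $R_j$. So does its isomorphism with $\Lie(M)$, because perfect complexes over $R[V]$ commute with filtered colimits. Thus $M_j\in\CCC_{R_j}$ for large $j$. The amplitude of $\Lie(M)$ descends as well.

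It remains to see that the set of $x\in\Spec R_j$ at which the fibre of $M_j$ lies in degrees $-1,0$ is open in the constructible topology, since then we can conclude by compactness. At such a point the fibre is a successive extension of complexes $N$ and $N[1]$ with $N$ elementary. The field $k(x)$ is the colimit of the reduced coordinate rings of the affine locally closed constructible sets containing $x$. By the first paragraph, the extension structure spreads out to one of these rings.
\end{proof}

%---------------------------------------------------------------

\section{From Dieudonn\'e complexes to group stacks}

A stack is called \emph{homogeneous} if it preserves fibre products of rings $B_1\times_{B_0}B_2$ whenever $B_1\to B_0$ is surjective with kernel of square zero.

\begin{Lemma}
\label{Le-lift}
Let $N$ be an ideal of square zero in a ring $S$. Let $Y$ be a homogeneous and formally smooth stack in groupoids (resp.\ sheaf of sets) over $S$ whose restriction $\bar Y$ to $S/N$ is a smooth algebraic stack (resp.\ space). Then $Y$ is a smooth algebraic stack (resp.\ space).
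\end{Lemma}

\begin{proof}
Let $\bar g:\bar U\to\bar Y$ be smooth with $\bar U$ affine; in the case of sheaves take $\bar g$ \'etale. Lift $\bar U$ to a smooth affine $S$-scheme $U$ and $\bar g$ to $g:U\to Y$. For $u\in U(B)$ and a $B$-module $J$, let $T_U(J)$ and $T_Y(J)$ be the Picard groupoids of lifts of $u$ and $g(u)$ to $B\oplus J$. By homogeneity and formal smoothness both are exact in $J$, and for $NJ=0$ they depend only on the reductions modulo $N$. Using $0\to NJ\to J\to J/NJ\to0$ we find that $T_U(J)\to T_Y(J)$ is always essentially surjective (resp.\ bijective). Lifts along an extension of square zero form torsors under these groupoids. So $g$ is formally smooth (resp.\ formally \'etale).

In the case of sheaves it follows that $U\times_Y\Spec B$ is represented by the \'etale $B$-scheme which lifts $\bar U\times_{\bar Y}\Spec B/NB$. So the maps $g$ form an \'etale atlas of $Y$. In the case of stacks, apply this result to the sheaves $U\times_Y\Spec B$ over $B$. It shows that the maps $g$ are representable and form a smooth atlas.
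\end{proof}

\begin{Thm}
\label{Th-rep}
For a Dieudonn\'e complex $M$ over $R$ we have $Z(M)[1]\in\SSS_R$. Moreover $Z(M)\in\GGG_R$ if and only if all fibres of $M$ lie in degree zero.
\end{Thm}

\begin{proof}
Let $X_n=\tau^{\le0}(Z(M)[n])$. We show that $X_{-1}$ is trivial, that $X_1\in\SSS_R$, and that for $n\ge2$ every class in $H^n(B,Z(M))$ vanishes \'etale locally on $B$.

Let $pR=0$. By Lemma \ref{Le-thick} all $X_n$ are Artin stacks of finite presentation, and $X_{-1}$ is trivial by Lemmas \ref{Le-field} and \ref{Le-alg}. Since $H^n(\Lie(M)\otimes J)=0$ for $n\ge2$, the triangle \eqref{Eq-def} shows that $X_1$ is smooth and that the unit section of $X_n$ is smooth for $n\ge2$. This section is surjective by Lemma \ref{Le-field}. Hence every point of $X_n$ lifts to it \'etale locally.

We pass from $R/p$ to $R$ by extensions of square zero. By \eqref{Eq-def}, the groups $H^n(B,Z(M))$ for $n\ne0,1$ are invariant under such extensions, and $X_1$ is homogeneous and formally smooth. So Lemma \ref{Le-lift} applies.

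If the fibres of $M$ lie in degree zero, the unit section of $X_1$ is faithfully flat on fibres, hence faithfully flat. Then $X_1=BG$ with $G\in\GGG_R$. The converse follows from Lemma \ref{Le-field}.
\end{proof}

A complex of sheaves will be called \emph{effective} if it is isomorphic to $Z(M)$ for some $M\in\CCC_R$. This notion is stable under shifts.

\begin{Cor}
\label{Co-limit}
Let $R=\varinjlim R_i$ as in Lemma \ref{Le-limit}. If $X\in\SSS_{R_i}$ becomes effective over $R$, then it becomes effective over some $R_j$.
\end{Cor}

\begin{proof}
Use Corollary \ref{Co-field}, Lemma \ref{Le-limit} and Theorem \ref{Th-rep}, and spread out an isomorphism between two group stacks of finite presentation.
\end{proof}

%---------------------------------------------------------------

\section{Full faithfulness over perfect rings}

For perfect complexes $M$ and $N$ over $D$ let
\[
K(M,N)=\cone\bigl(\RHom_D(N,M)\to\RHom(Z(M),Z(N))\bigr).
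\]
The condition $K(M,N)\in\DDD^{\ge2}$ means that $Z$ is bijective on $\Ext^i$ for $i\le1$ and injective on $\Ext^2$. For Dieudonn\'e complexes, $K(M,N)$ commutes with filtered colimits of base rings by \eqref{Eq-Wp} and Lemma \ref{Le-BD}.

\subsection{Inverting Frobenius}

Let $R$ be perfect. For $n\in\ZZ$ let $M^{(n)}$ be the base change of $M$ under the $n$-th power of the Frobenius of $R$. The operator $F$ defines a natural map $M^{(1)}\to M$ with cone $M/F$. By (W1), its image under $Z$ is the relative Frobenius of $Z(M)$.

We use the following theorem of Breen \cite{Breen-perf}: in sheaves of $\FF_p$-vector spaces on perfect $R$-algebras, $\RHom(\GG_a,\GG_a)$ is equal to $R[F^{\pm1}]$, in degree zero. Since $\GG_a$ has no higher cohomology on affine schemes, this can equally be read in presheaves.

\begin{Lemma}
\label{Le-Frob}
Let $R$ be perfect and $M,N\in\CCC_R$. Then
\[
\varinjlim_nK(M,N^{(n)})=0,\qquad\varinjlim_nK(M^{(-n)},N)=0 .
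\]
If $Z(M)=0$ then $M=0$.
\end{Lemma}

\begin{proof}
For the first formula we may replace $N$ by $D/p$. Then $\varinjlim Z(N^{(n)})$ is the colimit of $\WW/p$ along $f$. As $f$ is locally nilpotent on $\hat W$, this is the sheaf $\bar\GG_a:A\mapsto A_{\red}$ by \eqref{Eq-Wp}. By Lemmas \ref{Le-BD} and \ref{Le-thick} we have to show that
\begin{equation}
\label{Eq-Breen}
R[F^{\pm1}]\otimes_DM\to\RHom(Z(M),\bar\GG_a[1])
\end{equation}
is an isomorphism. This map is defined for all perfect $M$, so we may take $M=D$. Maps to $\bar\GG_a$ can be computed after restriction to perfect algebras, because $A\mapsto A_{\red}$ is left adjoint to their inclusion. There $\WW=W$ and $W/p=\GG_a$, so the assertion is Breen's theorem.

Frobenius is a natural transformation on both sides of $Z$. Hence twisting identifies the maps on $\Ext$ groups in the two direct systems, and the second formula follows. If $Z(M)=0$, then $\Lie(M)=0$ by \eqref{Eq-def}, so $F$ is invertible on $M$. Then \eqref{Eq-Breen} gives $M/p=0$.
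\end{proof}

\subsection{The complex associated to a Dieudonn\'e display}
\label{Subse-displays}

Let $R$ be nilperfect. Let $\PPP=(P,Q,\varphi,\varphi_1)$ be a Dieudonn\'e display over $R$, that is, a window over $\WW(R)$; in \cite{HL} this is called a sheared display. Base change gives sheaves $\tilde Q$ and $\tilde P$. By \cite[Theorem A]{HL} there is an exact equivalence $\PPP\mapsto\BT(\PPP)$ with the category of $p$-divisible groups, characterised by a natural exact sequence of fpqc sheaves
\begin{equation}
\label{Eq-HL}
0\to T_p\BT(\PPP)\to\tilde Q\xrightarrow{\varphi_1-1}\tilde P\to0 .
\end{equation}
Choose a normal decomposition $P=L\oplus T$ and consider the map of finite projective right $D$-modules
\begin{gather*}
(L\oplus T^{(f)})\otimes_{\WW(R)}D\to P\otimes_{\WW(R)}D,\\
l\otimes d\mapsto\varphi_1(l)\otimes Fd-l\otimes d,\qquad
t\otimes d\mapsto\varphi(t)\otimes d-t\otimes Vd .
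\end{gather*}
Let $M(\PPP)$ be its $D$-linear dual, in degrees $-1,0$. Then $\RHom_D(M(\PPP),\WW)$ is the complex $[\tilde Q\to\tilde P]$. If $L$ and $T$ are free and $g$ is the invertible matrix of $\varphi_1|_L\oplus\varphi|_T$, then $M(\PPP)$ is given by columns of generators $x,y$ and the relations
\begin{equation}
\label{Eq-rel}
g\binom{Fx}{y}=\binom{x}{Vy}.
\end{equation}

Now let $R$ be perfect and local. Displays are then equivalent to Dieudonn\'e modules, meaning $D$-modules which are finite free over $W(R)$ \cite[Lemma 2.4]{Lau}. The dual Dieudonn\'e module $P^*$ has a column basis $e=(e_L,e_T)$ with
\[
Fe=\operatorname{diag}(1,p)g^{-1}e,\qquad V(g^{-1}e)=\operatorname{diag}(p,1)e .
\]
So $x=e_L$ and $y=(g^{-1}e)_T$ satisfy \eqref{Eq-rel} and define a map $M(\PPP)\to P^*$. Modulo $V$ both sides are free over $R$ with basis $x$, and modulo $F$ both are free with basis $y$. Hence
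\begin{equation}
\label{Eq-Pstar}
M(\PPP)/p^n\cong P^*/p^n .
\end{equation}
As $\WW$ is derived $p$-complete we get $\RHom_D(P^*,\WW)\cong[\tilde Q\to\tilde P]$. In degree zero this identifies $\Hom_D(P^*,\WW)$ with $T_p\BT(\PPP)$ as subsheaves of $\tilde P$, so it is natural in $\PPP$. We write $G(P^*)=\BT(\PPP)$.

\subsection{Finite group schemes}

Let $R$ still be perfect and local. A $D$-module $N$ is called \emph{finite} if it is killed by a power of $p$ and has a resolution of length one by finite free $W(R)$-modules. Finite modules are stable under extensions.

Every finite module is the cokernel of an isogeny of Dieudonn\'e modules $P_1\to P_0$. Indeed, let $x$ be a column of generators of $N$ over $W(R)$, with $Fx=ax$ and $Vx=bx$. Let $P_0$ be free on two columns $e,e'$ with $Fe=(a-b)e+e'$ and $Ve=e'$, map these to $x$ and $Vx$, and let $P_1$ be the kernel.

By \eqref{Eq-Pstar} we have $N\in\CCC_R$, with fibres in degree zero. So $Z(N)\in\GGG_R$, and passing to fpqc sheaves in \eqref{Eq-HL} we find
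\[
Z(N)=\Ker(G(P_0)\to G(P_1)).
\]

\begin{Prop}
\label{Pr-finite}
Over a perfect local ring, $Z$ is an anti-equivalence from finite $D$-modules to finite locally free commutative $p$-group schemes. For finite $M$ and $N$ we have $K(M,N)\in\DDD^{\ge2}$.
\end{Prop}

\begin{proof}
The first part is the usual argument; cf.\ \cite[Proposition 8.1]{Lau}. By Raynaud's theorem \cite[3.1.1]{BBM}, every finite locally free commutative $p$-group scheme over a local ring is the kernel of an isogeny of $p$-divisible groups. This gives essential surjectivity. Write $M=P_0/P_1$ and $N=P_0'/P_1'$.

Let $\alpha:N\to M$ satisfy $Z(\alpha)=0$. After replacing $P_0'$ by $P_0'\times_MP_0$ we can lift $\alpha$ to $P_0'\to P_0$. Then $G(P_0)\to G(P_0')$ kills $Z(M)$, so it factors through $G(P_1)$. Thus $\alpha=0$.

Given $\beta:Z(M)\to Z(N)$, embed $Z(M)$ into $G(P_0\oplus P_0')$ as the graph of $\beta$. The quotient is $G(P_1'')$ for an isogeny $P_1''\to P_0\oplus P_0'$, with cokernel $M''$ say. We get maps $M\to M''\leftarrow N$. The first becomes an isomorphism under $Z$, so it is an isomorphism by Lemma \ref{Le-Frob}. The resulting map $N\to M$ induces $\beta$.

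By Lemma \ref{Le-Frob} the equivalence detects short exact sequences. Both categories are stable under extensions, so $Z$ is bijective on $\Ext^1$.

Let $\xi\in\Ext^2_D(N,M)$. By \eqref{Eq-Pstar} we have $\Ext^2_D(P_0'/p^m,M)=E/p^mE$, where $E=\Ext^1_D(M(\PPP'),M)$ is killed by a power of $p$, and the transition maps are multiplication by $p$. So $\xi$ vanishes on $P_0'/p^m$ for large $m$. Then $\xi$ is the boundary of a class $\eta\in\Ext^1_D(P_1'/p^mP_0',M)$. If $Z(\xi)=0$, the long exact sequences and the bijectivity on $\Ext^1$ show that $\eta$ extends to $P_0'/p^m$. Hence $\xi=0$.
\end{proof}

\begin{Prop}
\label{Pr-ff-perfect}
For Dieudonn\'e complexes $M$ and $N$ over a perfect ring $R$ we have $K(M,N)\in\DDD^{\ge2}$.
\end{Prop}

\begin{proof}
The complex $K(M,N)$ is bounded below, satisfies Zariski descent, and commutes with filtered colimits in $R$. So we may assume that $R$ is local. Then the modules in \eqref{Eq-MF} are finite.

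Assume first that $M$ is finite. The fibre of $K(M,N^{(n)})\to K(M,N^{(n+1)})$ is $K(M,N^{(n)}/F)$. By \eqref{Eq-MF} and Proposition \ref{Pr-finite} it is the fibre of a map between objects of $\DDD^{\ge2}$, so it lies in $\DDD^{\ge2}$. Thus the transition maps are injective on $H^i$ for $i\le1$. The colimit is zero by Lemma \ref{Le-Frob}, so $K(M,N)\in\DDD^{\ge2}$.

For general $M$, the fibre of $K(M^{(-n)},N)\to K(M^{(-n-1)},N)$ is $K(M^{(-n-1)}/F,N)[-1]$. By \eqref{Eq-MF} and the first case, this is again the fibre of a map between objects of $\DDD^{\ge2}$. We conclude in the same way.
\end{proof}

%---------------------------------------------------------------

\section{Deformations}

Let $M$ be a Dieudonn\'e complex over a nilperfect ring $R$, and let
\[
u:M\to\RHom(Z(M),\WW[1])
\]
be the evaluation map. Then $K(M,N)=\RHom_D(N,\cone u)$. For an $R$-module $J$, let $J\otimes\GG_a$ be the sheaf $A\mapsto J\otimes_RA$. Reducing $u$ modulo $V$ we can define
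\[
\kappa(J)=\cone\bigl(J\otimes_RM/V\to\RHom(Z(M),J\otimes\GG_a[1])\bigr).
\]

\begin{Lemma}
\label{Le-kappa}
We have $\kappa(J)\in\DDD^{\ge1}$ for all $J$.
\end{Lemma}

\begin{proof}
By Lemma \ref{Le-BD}, $\kappa$ sends short exact sequences to exact triangles and commutes with filtered colimits. It has a lower bound independent of $J$. Filtering $J$ by the $p^iJ$ we may assume that $pR=0$. For a residue field $k$ of $R$ we have $\kappa(k)=K(M_k,k[F])[1]$, so the assertion holds by Proposition \ref{Pr-ff-perfect}.

The smooth stack $Z(M)[1]$, the perfect $R[F]$-complex $M/V$, and the $R[F]$-linear map which defines $\kappa(R)$ all descend to a finitely generated subring $R_0\subseteq R$. So $\kappa$ extends to a functor on $R_0$-modules with the same formal properties. Call an $R_0$-module $J$ good if $\kappa(J)\in\DDD^{\ge1}$. Let $\Sigma$ be the image of $\Spec R\to\Spec R_0$. For $\Fp\in\Sigma$ the field $k(\Fp)$ is a direct summand of a residue field of $R$, so it is good. The injective hull of $R_0/\Fp$ is a union of successive extensions of $k(\Fp)$, so it is good as well.

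Let $J$ be an $R$-module. The multiplicities of this hull in the minimal injective resolution of $J$ over $R_0$ are the dimensions of the spaces $\Ext^i_{R_{0,\Fp}}(k(\Fp),J_\Fp)$. These are modules over $R\otimes_{R_0}k(\Fp)$, so they vanish for $\Fp\notin\Sigma$. Thus $J$ has a right resolution by good modules. Dimension shifting and the lower bound show that $J$ is good.
\end{proof}

\begin{Prop}
\label{Pr-deform}
Let $R=R'/J$ with $J^2=0$.
\begin{enumerate}
\item[(i)] For Dieudonn\'e complexes $M',N'$ over $R'$ with reductions $M,N$, the fibre of $K(M',N')\to K(M,N)$ lies in $\DDD^{\ge2}$.
\item[(ii)] If the reduction of $X'\in\SSS_{R'}$ is effective, then $X'$ is effective.
\end{enumerate}
\end{Prop}

\begin{proof}
Let $X'\in\SSS_{R'}$ have reduction $X=Z(M)[1]$. Choose a bounded above complex $P$ of projective abelian presheaves on nilperfect $R'$-algebras whose sheafification is $X'[-2]$. The terms of the exact sequence
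\[
0\to\hat W(JA)\to\WW(A)\to\WW(A/JA)\to0
\]
are sheaves without higher cohomology on nilperfect rings $A$. Applying $\Hom^\bullet(P,-)$ we get an exact sequence of complexes of $D_{R'}$-modules
\[
0\to H''\to H'\to H\to0 .
\]
Here $H'$ and $H$ compute $\RHom(X',\WW[2])$ and $\RHom(X,\WW[2])$, and $D_J$ kills $H$ and $H''$. Represent $M$ by a bounded complex of finite projective $D_R$-modules and $u$ by a chain map $M\to H$. Multiplication in $H'$ gives a map
\[
\mu:D_J\otimes_{D_R}M\to H'' .
\]
The element $V^i[x]F^j$ acts on $\WW(A)$ by $w\mapsto\vv^i[x\cdot w_0(f^jw)]$, where $w_0:\WW(A)\to A$ is the projection. By \eqref{Eq-DJ} it follows that $\cone\mu=R[V]\otimes_R\kappa(J)$. Here Lemma \ref{Le-BD} is used to take out the direct sum over $i$ and to replace $JA$ by $J\otimes A$. For every Dieudonn\'e complex $N$ over $R$, Lemma \ref{Le-kappa} now gives
\begin{equation}
\label{Eq-obs}
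\RHom_{D_R}(N,\cone\mu)=\Lie(N)\otimes_R\kappa(J)[-1]\in\DDD^{\ge2}.
\end{equation}

For (i) take $X'=Z(M')[1]$. Then we can take for $u$ the reduction of a chain map $u':M'\to H'$, and the fibre of $\cone u'\to\cone u$ is $\cone\mu$. So (i) follows from \eqref{Eq-obs}.

For (ii), lift the terms of $M$ to projective $D_{R'}$-modules, which form a graded module $M'$. Lift the differential and $u$ to graded maps $d':M'\to M'$ and $u':M'\to H'$. The pair $(d'^2,\,du'-u'd')$ is a $1$-cocycle in $\Hom^\bullet_{D_R}(M,\cone\mu)$, and changing the lifts changes it by an arbitrary coboundary. By \eqref{Eq-obs} we can make it zero. Then $M'$ is a perfect complex which lifts $M$. It is a Dieudonn\'e complex, because all conditions can be checked modulo a nilpotent ideal. The chain map $u'$ defines a homomorphism $X'\to Z(M')[1]$ in $\SSS_{R'}$. It is an isomorphism modulo $J$, hence an isomorphism.
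\end{proof}

\begin{Thm}
\label{Th-ff}
Let $R$ be nilperfect. For all Dieudonn\'e complexes $M,N$ over $R$ we have $K(M,N)\in\DDD^{\ge2}$. An object of $\SSS_R$ is effective if it is effective over $R_{\red}$.
\end{Thm}

\begin{proof}
We have $R_{\red}=\varinjlim R/I$, where $I$ runs through the nilpotent ideals containing $p$. For $i\le1$, Proposition \ref{Pr-deform} (i) shows that $H^iK(M,N)$ injects into the corresponding group over each $R/I$, hence into the group over $R_{\red}$. That group is zero by Proposition \ref{Pr-ff-perfect}. The second assertion follows from Corollary \ref{Co-limit} and Proposition \ref{Pr-deform} (ii).
\end{proof}

\begin{Cor}
\label{Co-23}
If two terms of an exact triangle of objects of $\SSS_R$ are effective, so is the third. The same holds for short exact sequences in $\GGG_R$.
\end{Cor}

\begin{proof}
The map of degree $0$ or $1$ between the two effective terms comes from $\CCC_R$ by Theorem \ref{Th-ff}. Take its cone.
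\end{proof}

%---------------------------------------------------------------

\section{Valuation rings}

Let $O$ be a valuation ring of characteristic $p$ and of rank at most one whose fraction field $C$ is algebraically closed. Then $O$ is perfect and henselian, and its residue field $k$ is algebraically closed. If the rank is one, $t$ denotes a non-zero element of the maximal ideal.

Every $X\in\SSS_O$ is normal, so its connected components are irreducible. If we take the component of the identity and remove the other components of its special fibre, we get an open subgroup $X^0$ with connected fibres. The quotient $X/X^0$ is an \'etale object of $\GGG_O$.

\subsection{Flat groups}

\begin{Prop}
\label{Pr-val-groups}
Every $G\in\GGG_O$ is effective.
\end{Prop}

\begin{proof}
We use Corollary \ref{Co-23} throughout, and the fact that quotients by flat subgroups of finite presentation exist as algebraic spaces. Finite groups are effective by Proposition \ref{Pr-finite}, and $\GG_a=Z(O[F])$. This settles the case of a field, so let the rank be one.

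An \'etale $G$ is a constructible sheaf. It is a successive extension of the sheaves $j_!\ZZ/p$ and $(\ZZ/p)/j_!\ZZ/p$, where $j$ is the inclusion of the generic point. Since $j_!\ZZ/p$ is the kernel of the \'etale surjection $t^{p-1}F-1:\GG_a\to\GG_a$, \'etale groups are effective.

In general we use induction on the relative dimension $d$. Choose $r$ such that $G_k/G_k[F^r]$ is smooth. Choose an \'etale map $\Spec A\to G$ and a point $y$ above the origin of $G_k$. Lift the $p^r$-th powers of a system of parameters of the Cohen--Macaulay ring $(A\otimes k)_y$ to $g_1,\ldots,g_d\in A_y$. By the slicing criterion for flatness, and since $O$ is henselian, $Y=\Spec A_y/(g_1,\ldots,g_d)$ is finite and flat over $O$. Its special fibre contains $G_k[F^r]$.

Let $d=0$. Then $Y\to G$ is \'etale, and all powers of $Y$ are strictly henselian. So the group law lifts uniquely to $Y$. The homomorphism $Y\to G$ has \'etale kernel and cokernel, hence $G$ is effective.

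Let $d>0$. As $G_C$ is commutative and torsion, the image of $Y_C$ lies in a finite subgroup scheme of $G_C$. Let $H\subseteq G$ be its schematic closure. It is flat and of finite type over a domain, hence of finite presentation \cite[I, 3.4.7]{RG}, and it is effective by the case $d=0$. Since $H_k\supseteq G_k[F^r]$, the quotient $G/H$ has smooth special fibre, so it is smooth. Thus we may assume that $G$ is smooth with connected fibres.

Now $G_C$ is unipotent, so there is a non-zero homomorphism $x:G_C\to\GG_a$. The local ring of an \'etale chart of $G$ at a generic point of the special fibre is essentially \'etale over a Gauss valuation ring. So it is a valuation ring with the value group of $O$. After scaling we may assume that $x$ is a unit there. Then $x$ is regular on an open subspace which is dense in both fibres. Such a subspace is schematically dense modulo every element of $O$, because $G$ is smooth. Writing $x$ locally as $x'/s$ with $s\in O$, we see that $x'$ is divisible by $s$. So $x$ extends to a homomorphism $G\to\GG_a$. It is non-zero on both fibres, hence faithfully flat, and its kernel is effective by induction.
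\end{proof}

\begin{Cor}
\label{Co-cover}
If $X\in\SSS_O$ receives a faithfully flat homomorphism from some $U\in\GGG_O$, then $X$ is effective.
\end{Cor}

\begin{proof}
The fibre $G$ of $U\to X$ lies in $\GGG_O$, and $X\to G[1]\to U[1]$ is an exact triangle in $\SSS_O$.
\end{proof}

\subsection{Coverings by Witt groups}

\begin{Lemma}
\label{Le-Witt}
Over an algebraically closed field $k$ we have
\[
\varinjlim_m\Ext^1(W_m,\GG_a)=0,\qquad\varinjlim_m\Ext^2(W_m,G)=0\quad(G\in\GGG_k).
\]
Every connected $X\in\SSS_k$ receives a faithfully flat homomorphism from some $W_m^n$. Every object of $\SSS_k$ is effective.
\end{Lemma}

\begin{proof}
We have $W_m=Z(D/DV^m)$, and the projections $W_{m+1}\to W_m$ correspond to right multiplication by $V$. Let $I=\varinjlim D/DV^m$. On $I$ the operator $V$ is surjective and locally nilpotent. Write $G=Z(N)$. Theorem \ref{Th-ff} applied to the Dieudonn\'e complexes $(D/DV^m)[1]$ gives
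\[
\varinjlim\Ext^i(W_m,G)=\Ext^i_D(N,I)\quad\text{for }i\le2 .
\]
For $N=k[F]$ the complex $\RHom_D(N,I)$ lies in degree zero. So for $N=k[F]/k[F]h$ it lies in degrees $0,1$. For $N=k[V]/k[V]h$ it is zero if $h$ has non-zero constant term, because $V$ is locally nilpotent on $I$. Since $k[V]/k[V]V=k[F]/k[F]F$, every elementary module is a successive extension of these. The two formulas follow.

A connected $X$ sits in a triangle $G[1]\to X\to U$, where $U$ is a smooth connected unipotent group. There is a surjection $W_m^n\to U$ \cite[VII, \S2]{Serre}. It lifts to $X$ after increasing $m$, and the lift is faithfully flat. The last assertion follows from Corollaries \ref{Co-cover} and \ref{Co-23}.
\end{proof}

In the rest of this section $O$ has rank one.

\begin{Lemma}
\label{Le-algebraise}
Let $X$ be a smooth algebraic stack of finite presentation over $O$ with $X_C=\Spec C$. For every flat $O$-algebra $A$ the functor $X(A)\to\varprojlim_rX(A/t^r)$ is an equivalence.
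\end{Lemma}

\begin{proof}
Let $\hat A$ be the $t$-adic completion of $A$. For a quasi-compact and quasi-separated algebraic space $Y$ over $A$, \cite[Theorems 1.1 and 1.4]{Bhatt} give
\[
Y(\hat A)=\varprojlim Y(A/t^r),\qquad Y(A)=Y(\hat A)\times_{Y(\hat A[1/t])}Y(A[1/t]).
\]
Apply this to the space of isomorphisms between two objects of $X(A)$, whose restriction to $A[1/t]$ is $\Spec A[1/t]$. We obtain full faithfulness.

Let $U\to X$ be a smooth affine atlas, let $U\times_OU=\Spec B$, and let $I\subseteq B$ be the ideal of the diagonal. The flat $O$-algebra $B+I[1/t]=\bigcup_sB[I/t^s]$ has the same reductions modulo $t^r$ as $B/I$. By full faithfulness the two projections become isomorphic in $X$ over this algebra, hence over $B[I/t^s]$ for some $s$. Thus two points of $U$ with values in a flat $O$-algebra are isomorphic in $X$ if they are congruent modul $t^s$.

Both sides of the lemma are \'etale stacks on $\Spec A$, so essential surjectivity is an \'etale local question. By smoothness, a formal object comes locally from a point $\hat a\in U(\hat A)$, and locally $\hat a$ is congruent modulo $t^s$ to a point $a\in U(A)$. Then $a$ induces the given formal object.
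\end{proof}

\begin{Prop}
\label{Pr-val-stacks}
Every $X\in\SSS_O$ is effective.
\end{Prop}

\begin{proof}
We may assume that $X=X^0$. We first reduce to the case $X_C=0$.

By Lemma \ref{Le-Witt} there is a faithfully flat homomorphism $U_C\to X_C$ with $U=W_m^n=\Spec A$ over $O$. Let $U_\infty$ be the inverse limit of copies of $U$ under multiplication by $[t]$. Its coordinate ring is $O\times_CA[1/t]$, where $A[1/t]\to C$ is the counit, and the powers of $U_\infty$ have the same description. If one of two ring homomorphisms with a common target is surjective, the spectrum of their fibre product is a pushout in the category of quasi-separated algebraic stacks \cite[\S4]{AHHR}. Hence $U_C\to X_C$ extends to a homomorphism $U_\infty\to X$. By finite presentation we get a homomorphism $U\to X$ which is faithfully flat over $C$.

Let $X_1$ be its cone. Then $X_{1,C}=BH_C$ for an algebraic group $H_C$. Let $H$ be the schematic closure of $H_C$ in the automorphism group of the origin of $X_1$; as before $H\in\GGG_O$. Let $X_2$ be the cone of $H[1]\to X_1$. Both $X_1$ and $X_2$ lie in degrees $-1,0$. They are algebraic by Lemma \ref{Le-alg}. They are smooth with connected fibres, because $X\to X_1\to X_2$ are fppf coverings. By Corollary \ref{Co-23} we may replace $X$ by $X_2$, so that $X_C=0$.

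Now choose a faithfully flat homomorphism $W_m^n\to X_k$. For a suitable choice of $t$ it lifts to $O/t$, since $k$ is the colimit of these rings. We claim that a homomorphism $W_m^n\to X$ over $O/t^r$ lifts to $O/t^{r+1}$ after increasing $m$. By Lemma \ref{Le-Witt} and Theorem \ref{Th-ff} we have $X=Z(M)[1]$ over $O/t^{r+1}$. By \eqref{Eq-def} and Lemma \ref{Le-BD} the obstruction lies in
\[
H^2\bigl(\Lie(M)\otimes\RHom_{O/t}(W_m^n,\GG_a)\bigr).
\]
As $\Lie(M)$ has amplitude in $[0,1]$, this involves only $\Ext^i(W_m,\GG_a)$ for $i=1,2$. Over every $\FF_p$-algebra these groups arise by flat base change from $\FF_p$. So they vanish in the colimit over $m$ by Lemma \ref{Le-Witt}, and the claim follows.

We obtain compatible homomorphisms $W^n\to X$ over all $O/t^r$. Such a homomorphism consists of an object of $X$ over $W^n$ and an isomorphism over $(W^n)^2$, subject to identities over $(W^n)^2$ and $(W^n)^3$. These schemes are affine and flat over $O$, so Lemma \ref{Le-algebraise} gives a homomorphism $W^n\to X$ over $O$. By finite presentation it factors through some $W_m^n$. The resulting homomorphism is faithfully flat on both fibres, hence faithfully flat, and Corollary \ref{Co-cover} applies.
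\end{proof}

%---------------------------------------------------------------

\section{Equivalence of categories}

\subsection{Descent}

A ring homomorphism $R\to R^0$ with fibre $I\in\DDD(R)$ is called \emph{descendable} if $I^{\otimes c}\to R$ is zero for some $c$. Equivalently, $R$ lies in the thick subcategory of $\DDD(R)$ generated by the complexes of $R^0$-modules. Then $\Spec R^0\to\Spec R$ is surjective, and $\DDD(R)=\varprojlim\DDD(R^\bullet)$ for the derived \v Cech nerve $R^\bullet$. See \cite[\S3]{Mathew} and \cite[\S11]{BS}. For perfect rings the derived nerve is the usual one, and the perfection of an $h$-covering of noetherian $\FF_p$-algebras is descendable \cite[Lemma 3.16 and Theorem 11.27]{BS}.

\begin{Prop}
\label{Pr-descent}
Let $R\to R^0$ be a descendable homomorphism of perfect rings. If $X\in\SSS_R$ is effective over $R^0$, then $X$ is effective.
\end{Prop}

\begin{proof}
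By Theorem \ref{Th-ff}, the stacks $X_{R^\bullet}$ come from a Cartesian cosimplicial system of Dieudonn\'e complexes $M^\bullet$, which is killed by a power of $p$. Let $M=\Tot M^\bullet$. We have $D_{R^n}=W(R^n)\otimes_{W(R)}D_R$. So the map $D_{R^n}\otimes_{D_R}M\to M^n$ is an isomorphism modulo $p$ by descent for $\DDD(R)$, and hence it is an isomorphism.

We show that $M\in\CCC_R$. The complex $M/F$ is perfect over $R$, since dualisability descends. It remains to see that $N=M/V$ is perfect over $R[F]$. The category $\DDD(R[F])$ is symmetric monoidal under $\otimes_R$, and it contains $R\to R^0$ and $I$. By the analogue of \eqref{Eq-standard}, a map in $\DDD(R[F])$ which is zero in $\DDD(R)$ factors through a complex induced from $R$. So the composition of two such maps is zero, and $I^{\otimes2c}\to R$ is zero in $\DDD(R[F])$. Therefore every $Y\in\DDD(R[F])$ is functorially a retract of a successive extension of the complexes $R^0\otimes I^{\otimes j}\otimes Y$ with $j<2c$. Since $R^0\otimes N$ is perfect over $R^0[F]$, it follows that $\RHom_{R[F]}(N,Y)$ commutes with direct sums in $Y$. Thus $N$ is perfect. So $M\in\CCC_R$, and $M$ is a Dieudonn\'e complex because $\Spec R^0\to\Spec R$ is surjective.

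Next we claim that
\begin{equation}
\label{Eq-descent}
\RHom(X,\WW)\cong\Tot\RHom(X_{R^\bullet},\WW).
\end{equation}
We may replace $\WW$ by $\WW/p$. By Lemma \ref{Le-BD} it suffices to prove the analogous assertion for $R\Gamma(A,\WW/p)$, where $A$ is \'etale over a polynomial algebra. We compute this with the covering $A\to S=A_{\perf}$, which commutes with base change to $R^n$. Each term of its \v Cech nerve has the form $S\otimes_{\FF_p}(\FF_p\oplus\Fm)$, where
\[
\FF_p\oplus\Fm=\FF_p[y_1^{1/p^\infty},\ldots,y_e^{1/p^\infty}]/(y_1,\ldots,y_e).
\]
For every perfect ring $S$ we have $\hat W(\Fm\otimes S)=\hat W(\Fm)\otimes_{\ZZ_p}W(S)$. Indeed, this reduces to nilpotent algebras $\Fm$ and then to $\Fm^2=0$, where it is clear. So by \eqref{Eq-Wp}, the value of $\WW/p$ on each term is an extension of $S$ by $(\hat W(\Fm)/p)\otimes_{\FF_p}S$, functorially in $S$. Both pieces satisfy descent along $S\to S\otimes_RR^\bullet$. This proves \eqref{Eq-descent}.

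By \eqref{Eq-descent} the evaluation maps of $M^\bullet$ give a map $M\to\RHom(X,\WW[2])$, that is, a homomorphism $X\to Z(M)[1]$ in $\SSS_R$. It is an isomorphism over $R^0$, hence on all geometric fibres.
\end{proof}

\subsection{The classification}

\begin{proof}[Proof of Theorem \ref{Th-B}]
The functor is defined by Theorem \ref{Th-rep} and fully faithful by Theorem \ref{Th-ff}. If $M\in\CCC_R$ satisfies $Z(M)=0$, then $M$ is a Dieudonn\'e complex by Corollary \ref{Co-field}, so $M=0$. Hence $Z$ detects exact triangles.

Let $X\in\SSS_R$. To show that $X$ is effective we may assume by Theorem \ref{Th-ff} that $R$ is perfect, and then that $R$ is the perfection of a finitely generated $\FF_p$-algebra $R_0$. By a test ring we mean an $R_0$-algebra $O$ which is a valuation ring with algebraically closed fraction field.

We claim that $X_O$ is effective for every test ring $O$. Intersecting $O$ with the algebraic closure of the fraction field of the image of $R_0$, we may assume that $O$ has finite rank. Rank at most one is covered by Lemma \ref{Le-Witt} and Proposition \ref{Pr-val-stacks}. Otherwise let $\Fp$ be a prime which is neither zero nor maximal. The exact sequence
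\[
0\to O\to O_\Fp\times O/\Fp\to k(\Fp)\to0
\]
shows that $O\to O_\Fp\times O/\Fp$ is descendable. The claim follows from Proposition \ref{Pr-descent} by induction on the rank.

Let $(R_\alpha)$ be the family of finitely generated $R_0$-algebras over whose perfection $X$ is effective. By Corollary \ref{Co-limit}, every test ring receives a map from some $R_\alpha$. A finite subfamily has the same property. Otherwise, choose for each finite subfamily a test ring which receives a map from none of its members. A suitable ultraproduct of these is a test ring which receives a map from no $R_\alpha$ at all. The product of the finite subfamily is an $h$-covering of $R_0$, so Proposition \ref{Pr-descent} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th-A}]
The equivalence follows from Theorems \ref{Th-B} and \ref{Th-rep} and Corollary \ref{Co-field}. The formula for cohomology holds because $G=Z(M)$ and $R\Gamma(A,\WW)=\WW(A)$. The criterion for smoothness is Lemma \ref{Le-field} (iii).

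Finiteness of $G$ can be checked over the local rings of $R_{\red}$. The same holds for perfectness of $M/V$ over $R$, by the argument of Lemma \ref{Le-limit} with $R[F]$ in place of $R[V]$. So let $R$ be perfect and local. Then $M/V$ is perfect over $R$ if and only if $M$ is perfect over $W(R)$. Since the closed fibre of $M$ lies in degree zero, this means that $M$ is a finite module. Now use Proposition \ref{Pr-finite}.
\end{proof}

For an arbitrary ring $R$ in which $p$ is nilpotent, define a Dieudonn\'e complex over $R$ to be a compatible system of Dieudonn\'e complexes over all nilperfect $R$-algebras.

\begin{Cor}
\label{Co-general}
The equivalences of Theorems \ref{Th-A} and \ref{Th-B} hold over every ring in which $p$ is nilpotent.
\end{Cor}

\begin{proof}
The $2$-categories $\SSS_R$ and the categories $\GGG_R$ satisfy fppf descent and commute with filtered colimits of rings. So they are stacks for our topology, for which the nilperfect rings form a basis.
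\end{proof}

\begin{Remark}
\label{Re-sharp}
Over $\bar\FF_2$ we have $\Ext^2(\alpha_2,\GG_m)\ne0$ by \cite{Breen-2}, and thus $\Ext^2(\alpha_2,\mu_2)\ne0$. The corresponding $\Ext^2$ of $D$-modules vanishes, because $V$ is invertible on one module and zero on the other. So the bound in Theorem \ref{Th-ff} is sharp for $p=2$. By Lemma \ref{Le-field}, a non-zero class gives a flat, non-smooth group stack which is not effective.
\end{Remark}

\subsection{Groups which are not torsion}

\begin{proof}[Proof of Theorem \ref{Th-C}]
We have $Z(M)/p=Z(M/p)[1]$, so the functor is well defined. For two complexes $M,N$ as in the theorem define $K=K(M,N)$ as before. It is derived $p$-complete, and $K(M/p,N/p)=K/p\oplus(K/p)[-1]$. So $K\in\DDD^{\ge2}$ by Theorem \ref{Th-ff}, and $Z$ is fully faithful.

Let $\FFF$ be given. For a finite abelian $p$-group $\Lambda$ with Pontryagin dual $\Lambda^\vee$, the complex $\FFF\otimes\Lambda^\vee$ is a successive extension of copies of $\FFF/p$, so it lies in $\SSS_R$. Let $M_\Lambda$ be its Dieudonn\'e complex. The functor $\Lambda\mapsto M_\Lambda$ is additive and exact. In the triangles
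\[
M_{p^{n-1}\ZZ/p^n\ZZ}[1]\to M_{\ZZ/p^n}/p\to M_{\ZZ/p}
\]
the left hand terms have zero transition maps. So the middle tower is essentially constant with value $M_{\ZZ/p}$. For $M=\varprojlim M_{\ZZ/p^n}$ it follows that $M/p=M_{\ZZ/p}$, and that
\[
\FFF\otimes\QQ_p/\ZZ_p[-1]=\varinjlim Z(M_{\ZZ/p^n})\to Z(M)
\]
is an isomorphism modulo $p$. Taking $p$-completions we get $\FFF\cong Z(M)$.

For a smooth group $G$, the complex $G^\wedge/p$ is the smooth quotient stack of $p:G\to G$. For a $p$-divisible group it is $BG[p]$.

Finally let $G=\BT(\PPP)$. By \eqref{Eq-rel}, the complex $\Lie(M(\PPP))$ becomes a finite projective module over $R/p$, so it is perfect over $R$. By \eqref{Eq-Pstar} the fibres of $M(\PPP)/p^n$ lie in degree zero. Thus $Z(M(\PPP)/p^n)$ lies in $\GGG_R$, and by \eqref{Eq-HL} it is $G[p^n]$, compatibly in $n$. Hence $Z(M(\PPP)^\wedge)=G^\wedge$.
\end{proof}

For a smooth commutative group $G$ of finite presentation, let $M(G)$ be the complex which corresponds to $G^\wedge$. The proof of the next result is a variant of Drinfeld's proof of the Serre--Tate theorem \cite{Katz}.

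\begin{Cor}
\label{Co-ST}
Let $R'\to R$ be a surjection of nilperfect rings with nilpotent kernel. Then smooth commutative group algebraic spaces of finite presentation over $R'$ are equivalent to pairs consisting of such a group $G$ over $R$ and a lift of $M(G)$, under $p$-completed base change, to a complex $M'$ over $D_{R'}$ as in Theorem \ref{Th-C}.
\end{Cor}

\begin{proof}
We may assume that the kernel $N$ has square zero. Let $i:\Spec R\to\Spec R'$. For a smooth lift $G'$ of $G$, the fibre of $G'\to Ri_*G$ is the sheaf $B\mapsto\Lie(G')\otimes NB$. It is killed by a power of $p$, so
\begin{equation}
\label{Eq-ST}
G'=Ri_*G\times_{Ri_*G^\wedge}G'^\wedge .
\end{equation}
With Theorem \ref{Th-C} this gives full faithfulness.

Given $(G,M')$, define $\FFF$ by the right hand side of \eqref{Eq-ST}, with $Z(M')$ in place of $G'^\wedge$. Then $\FFF^\wedge=Z(M')$. If $p^rR'=0$, then $\Lie(M')$ is a direct summand of $\Lie(M'/p^r)$, so it is perfect. It is projective in degree zero, because the fibres of $\Lie(M'/p)$ are those of $\Lie(M')\oplus\Lie(M')[-1]$. The fibre of $G\to G^\wedge$ is invariant under extensions of square zero, as in \eqref{Eq-ST}. So $\FFF$ satisfies \eqref{Eq-def} with $\Lie(M')$. By Lemma \ref{Le-lift}, $G'=\tau^{\le0}\FFF$ is a smooth algebraic space which lifts $G$. The maps from $G'$ and from $\FFF$ to $Ri_*G$ have the same fibre, so $G'=\FFF$.
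\end{proof}

\appendix

\section{Flat cohomology of the Zink ring}

The following result is announced in \cite{BMV,Drinfeld} for the fpqc topology. We give a proof for the topology used here. The functor $\Lambda$ below is used in \cite[\S2]{HL} to treat $H^1$.

\begin{Prop}
\label{Pr-acyclic}
For a nilperfect ring $A$ we have $R\Gamma(A,\WW)=\WW(A)$.
\end{Prop}

\begin{proof}
It suffices to show that the augmented \v Cech complex of $\WW$ is exact for every covering of nilperfect rings. By derived completeness we may replace $\WW$ by $\WW/p$. The functor $A_{\red}$ is the colimit of $A/p$ along Frobenius, so it satisfies descent. By \eqref{Eq-Wp} it remains to treat $\hat W/p$. The Artin--Hasse exponential makes $\hat W(A)$ a functorial direct summand of $\Lambda(A)=\Ker(A[T]^*\to A^*)$, so it suffices to treat $\Lambda/p$.

Let $N(A)$ be the fibre of $R\Gamma(A[T],\GG_m)\to R\Gamma(A,\GG_m)$. This is a finitary complex of fppf sheaves, so it satisfies descent. On affine schemes, $H^i(-,\GG_m)$ for $i\ge1$ depends only on the reduction. Hence there is an exact triangle
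\[
\Lambda(A)\to N(A)\to N(S),\qquad S=A_{\red},
\]
and it suffices to show that $N(S)/p=0$. Since $S$ is perfect we have $R\Gamma(S,\GG_m)/p=0$. On the \'etale site of $S[T]$ there is the exact sequence
\[
0\to\GG_m\xrightarrow{p}\GG_m\xrightarrow{d\log}\Omega^1\xrightarrow{1-C}\Omega^1\to0,
\]
where $C$ is the Cartier operator \cite[\S2]{AM}. As $C$ is locally nilpotent on $S[T]\,dT$, the map $1-C$ is bijective on global sections. Thus $R\Gamma(S[T],\GG_m)/p=0$.
\end{proof}

\begin{thebibliography}{AHHR}

\bibitem[AHHR]{AHHR} J.~Alper, J.~Hall, D.~Halpern-Leistner, D.~Rydh: Artin algebraization for pairs with applications to the local structure of stacks and Ferrand pushouts. Forum Math.\ Sigma 12 (2024).

\bibitem[AM]{AM} M.~Artin, J.~S.~Milne: Duality in the flat cohomology of curves. Invent.\ Math.\ 35 (1976).

\bibitem[BBM]{BBM} P.~Berthelot, L.~Breen, W.~Messing: Th\'eorie de Dieudonn\'e cristalline II. Lecture Notes in Math.\ 930, Springer, 1982.

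\bibitem[Bh]{Bhatt} B.~Bhatt: Algebraization and Tannaka duality. Camb.\ J.\ Math.\ 4 (2016).

\bibitem[BL]{BL} B.~Bhatt, J.~Lurie: A Riemann--Hilbert correspondence in positive characteristic. Camb.\ J.\ Math.\ 7 (2019).

\bibitem[BMV]{BMV} B.~Bhatt, A.~Mathew, V.~Vologodsky: Sheared Witt vectors. arXiv:2607.01178.

\bibitem[BS]{BS} B.~Bhatt, P.~Scholze: Projectivity of the Witt vector affine Grassmannian. Invent.\ Math.\ 209 (2017).

\bibitem[BO]{BO} D.~Bragg, M.~Olsson: Representability of cohomology of finite flat abelian group schemes. arXiv:2107.11492.

\bibitem[Br1]{Breen-2} L.~Breen: On a nontrivial higher extension of representable abelian sheaves. Bull.\ Amer.\ Math.\ Soc.\ 75 (1969).

\bibitem[Br2]{Breen-perf} L.~Breen: Extensions du groupe additif sur le site parfait. In: Surfaces alg\'ebriques, Lecture Notes in Math.\ 868, Springer, 1981.

\bibitem[DG]{DG} M.~Demazure, P.~Gabriel: Groupes alg\'ebriques I. Masson, 1970.

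\bibitem[Dr]{Drinfeld} V.~Drinfeld: Ring stacks conjecturally related to the stacks $\BT_n^{G,\mu}$. arXiv:2510.04958.

\bibitem[EK]{EK} M.~Emerton, M.~Kisin: The Riemann--Hilbert correspondence for unit $F$-crystals. Ast\'erisque 293 (2004).

\bibitem[GM]{GM} Z.~Gardner, K.~Madapusi: An algebraicity conjecture of Drinfeld and the moduli of $p$-divisible groups. Preprint, 2024.

\bibitem[HL]{HL} M.~Hoff, E.~Lau: Sheared displays and $p$-divisible groups. arXiv:2601.12565.

\bibitem[Ka]{Katz} N.~Katz: Serre--Tate local moduli. In: Surfaces alg\'ebriques, Lecture Notes in Math.\ 868, Springer, 1981.

\bibitem[KM]{KM} C.~Kothari, J.~Mundinger: Cartier--Dieudonn\'e theory of connected group schemes. arXiv:2609.30586.

\bibitem[La1]{Lau} E.~Lau: Relations between Dieudonn\'e displays and crystalline Dieudonn\'e theory. Algebra Number Theory 8 (2014).

\bibitem[La2]{Lau-Gerbe} E.~Lau: The Shimurian BT stack is a gerbe over truncated displays. arXiv:2510.23207.

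\bibitem[MM]{MM} K.~Madapusi, S.~Mondal: Perfect $F$-gauges and finite flat group schemes. arXiv:2509.01573.

\bibitem[Ma]{Mathew} A.~Mathew: The Galois group of a stable homotopy theory. Adv.\ Math.\ 291 (2016).

\bibitem[RG]{RG} M.~Raynaud, L.~Gruson: Crit\`eres de platitude et de projectivit\'e. Invent.\ Math.\ 13 (1971).

\bibitem[RT]{RT} M.~Romagny, D.~Tossici: Smooth affine group schemes over the dual numbers. arXiv:1802.06989.

\bibitem[Sc]{Scholze} P.~Scholze: Lectures on condensed mathematics. Lecture notes, Bonn, 2019.

\bibitem[Se]{Serre} J.-P.~Serre: Groupes alg\'ebriques et corps de classes. Hermann, 1959.

\bibitem[SGA4]{SGA4} M.~Artin, A.~Grothendieck, J.-L.~Verdier: Th\'eorie des topos et cohomologie \'etale des sch\'emas III. Lecture Notes in Math.\ 305, Springer, 1973.

\bibitem[To]{Toen} B.~To\"en: Descente fid\`element plate pour les $n$-champs d'Artin. Compos.\ Math.\ 147 (2011).

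\bibitem[Zi]{Zink} T.~Zink: A Dieudonn\'e theory for $p$-divisible groups. In: Class field theory -- its centenary and prospect, Adv.\ Stud.\ Pure Math.\ 30, 2001.

\end{thebibliography}

\end{document}
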